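\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbf A}
\newcommand{\w}{\mathsf w}
\newcommand{\q}{\mathsf q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Surface waves on current-vortex sheets]{Justification of weakly nonlinear surface waves on incompressible current-vortex sheets}
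\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weakly nonlinear surface waves of Al\`\i{} and Hunter describe exact current-vortex sheets in three-dimensional ideal incompressible magnetohydrodynamics. Under the Syrovatskij condition, oscillating data at the weakly nonlinear scale have a lifespan independent of the wavelength. The amplitude equation is valid for as long as its solution is smooth, non-resonant waves with several phases superpose, and WKB expansions are accurate to all orders. This settles the stability problem left open by Pierre and Coulombel.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}

Let an ideal incompressible plasma fill the slab $\T^2\times(-1,1)$, where $\T=\R/2\pi\Z$, and write $x=(x',x_3)$. A current-vortex sheet consists of a front $x_3=f(t,x')$ and, in each region $\pm(x_3-f)>0$, a velocity $u$, a magnetic field $h$ and a total pressure $p$ satisfying
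\begin{equation}\label{mhd}
\begin{aligned}
&\p_tu+u\cdot\na u-h\cdot\na h+\na p=0,\qquad \dv u=0,\\
&\p_th+u\cdot\na h-h\cdot\na u=0,\qquad\qquad\ \dv h=0.
\end{aligned}
\end{equation}
With $N=(-\na'f,1)$ and $[p]=p^+-p^-$, the boundary conditions are
\begin{equation}\label{bc}
\p_tf=u^\pm\cdot N,\quad h^\pm\cdot N=0,\quad [p]=0\ \text{ on the front},\qquad u_3=h_3=0\ \text{ on the walls}.
\end{equation}
Constant horizontal fields $U^\pm,H^\pm$ and $f=0$ form a planar sheet $W_*$. Throughout the paper we assume the strict Syrovatskij condition
\begin{equation}\label{syr}
\q(k):=\tfrac12(H^+\cdot k)^2+\tfrac12(H^-\cdot k)^2-\tfrac14([U]\cdot k)^2>0\qquad(k\in\R^2\setminus0).
\end{equation}

Put $\bar U=\frac12(U^++U^-)$. A \emph{surface phase} is a pair $(\tau,\xi)$ with $\xi\ne0$ and $(\tau+\bar U\cdot\xi)^2=\q(\xi)$. For such a pair we set
\[
c^\pm=\tau+U^\pm\cdot\xi,\qquad b^\pm=H^\pm\cdot\xi,\qquad \gamma=(c^+)^2-(b^+)^2=(b^-)^2-(c^-)^2 .
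\]
Note that $c^++c^-\neq0$. A weakly nonlinear surface wave of wavelength $\e$ is the formal solution
\[
f\approx\e^2\psi(t,x',\theta),\qquad (u,h)^\pm\approx(U,H)^\pm+\e\,(c^\pm m^\pm,b^\pm m^\pm)\Big(t,x',\theta,\frac{x_3-f}{\e}\Big),
\]
where $\theta=(\tau t+\xi\cdot x')/\e$, the real profile is $\psi=\sum_{n\ne0}\psi_n(t,y)e^{in\theta}$, and
\begin{equation}\label{m}
m^\pm(t,y,\theta,Y)=\sum_{n\neq0}\psi_n\Big(\pm|n|\frac{\xi}{|\xi|}+in\,e_3\Big)e^{in\theta\mp|n||\xi|Y}.
\end{equation}
The profile has to solve the amplitude equation
\begin{equation}\label{amp}
\mathcal T\psi_n+i\gamma|\xi|\sgn(n)\sum_{n_1+n_2=n}\frac{2|nn_1n_2|}{|n|+|n_1|+|n_2|}\,\psi_{n_1}\psi_{n_2}=0,
\end{equation}
with $\mathcal T=(c^++c^-)\p_t+\sum_\pm(c^\pm U^\pm-b^\pm H^\pm)\cdot\na_y$. The problem is to decide whether exact solutions with such data exist on a time interval independent of $\e$, and whether they follow the formal wave.

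\subsection{Backgrounds}

A priori estimates for \eqref{mhd}--\eqref{bc} were obtained in \cite{CMST} under a condition stronger than \eqref{syr}. Local well-posedness under the Syrovatskij condition is due to Sun, Wang and Zhang \cite{SWZ1}, who applied the same method to the plasma-vacuum interface in \cite{SWZ2}. See also \cite{LX} for general interfaces, \cite{Pi} for analytic data, and \cite{CL} for a global result in two dimensions. These theorems do not give a uniform lifespan here, since a surface wave has $H^r$ norm of order $\e^{3/2-r}$.

Al\`\i{} and Hunter \cite{AH} derived the amplitude equation in two dimensions. It also occurs as a model for Rayleigh waves \cite{HIZ}, and it has local smooth solutions \cite{Hu,PC}. In three dimensions, Pierre and Coulombel \cite{PC} constructed approximate solutions of arbitrarily high order for a single phase, under non-resonance assumptions. They explicitly left open whether exact solutions stay close to them, because of the nonlocal nature of the problem.

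Surface waves have been justified in other settings: by Marcou \cite{Ma} for a class of hyperbolic boundary problems in a fixed domain, and by Coulombel and Williams \cite{CW} for pulses in two-dimensional elasticity. Neither result applies to \eqref{mhd}--\eqref{bc}.

\subsection{Main results}

Fix nonzero vectors $\xi_1,\dots,\xi_d\in\R^2$, and let $\e$ range over small numbers with $\xi_l/\e\in\Z^2$ for all $l$. We divide $t$, $x$ and $f$ by $\e$. The equations do not change, the walls move to $x_3=\pm1/\e$, and the interval $[0,T]$ becomes $[0,T/\e]$. Unless stated otherwise we use these rescaled variables. Horizontal frequencies are then $k\in\e\Z^2$.

Let $\Omega^\pm=\{0<\pm x_3<1/\e\}$ and $\Gamma=\{x_3=0\}$. All fields are pulled back to $\Omega^\pm$ by the harmonic coordinate
\[
\Phi(x)=(x',x_3+\vp),\qquad \vp=\cE f,
\]
where $\cE f$ is harmonic in $\Omega^\pm$, equals $f$ on $\Gamma$, and vanishes on the walls. We introduce the weight
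\[
w(k)=1+\min\Big\{|j|_1+|n|_1:\ k=\e j+\textstyle\sum_l n_l\xi_l,\ j\in\Z^2,\ n\in\Z^d\Big\}
\]
and the Fourier multiplier $\w=w(D')$. All $L^2$ norms use the averaged measure in $x'$ and Lebesgue measure in $x_3$. On $\Omega^+\cup\Omega^-$ put
\[
\|a\|_r^2=\sum_{l=0}^r\|\w^{r-l}\p_3^la\|_{L^2}^2,\qquad \|a\|_{r,1}=\|a\|_r+\|\na a\|_r .
\]
For a triple $W=(f,u,h)$, let $\|W\|_{X^r}=\|\na\cE f\|_{r,1}+\|u\|_{r,1}+\|h\|_{r,1}$. We fix an integer $s\ge2d+10$. Constants never depend on $\e$.

A \emph{state} is a triple satisfying the time-independent constraints: the divergence conditions, $[u\cdot N]=0$, $h^\pm\cdot N=0$, and the wall conditions. An \emph{approximate solution} is a smooth pair $(W^a,p^a)$ which satisfies \eqref{mhd}--\eqref{bc}, except that the two evolution equations in \eqref{mhd} have right-hand sides $R=(R^u,R^h)$.

\begin{theorem}[Uniform lifespan]\label{T1}
There are $c,C>0$ with the following property. If $A\ge1$, $A\e\le c$, and $W_0$ is a state with $\|W_0-W_*\|_{X^s}\le A\e$, then the solution with datum $W_0$ exists on $[0,c/(A\e)]$ and satisfies $\|W-W_*\|_{X^s}\le CA\e$.
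\end{theorem}

By Lemma \ref{prod}(d), this covers all states that differ from $W_*$ by $\e$ times a smooth profile in $(\e x',\xi_1\cdot x',\dots,\xi_d\cdot x',x_3)$, with fields decaying in $x_3$. No polarization or non-resonance condition is imposed. In the original variables the lifespan is at least $c/A$.

\begin{theorem}[Stability]\label{T2}
Given $A\ge1$ and $T>0$, there are $\e_0,\sigma_0,C>0$ with the following property. Let $\e\le\e_0$, and let $(W^a,p^a)$ be an approximate solution on $[0,T/\e]$ with
\[
\|W^a-W_*\|_{X^{s+1}}+\|\na p^a\|_{s+1}\le A\e .
\]
Let $W_0$ be a state with
\[
\sigma:=\|W_0-W^a(0)\|_{X^s}+\int_0^{T/\e}\|R\|_{s,1}\,dt\le\sigma_0\e .
\]
Then the solution with datum $W_0$ exists on $[0,T/\e]$, and $\|W-W^a\|_{X^s}\le C\sigma$.
\end{theorem}

Now let $(\tau_l,\xi_l)$, $1\le l\le d$, be pairwise non-proportional surface phases. We exclude resonances between two different phases and an Alfv\'en wave:
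\begin{equation}\label{nr}
n(c_l^\pm+\iota b_l^\pm)+n'(c_{l'}^\pm+\iota b_{l'}^\pm)\ne0\qquad(l\ne l',\ \ n,n'\in\Z\setminus0,\ \ \iota=\pm1).
\end{equation}
This condition is empty when $d=1$, and no Diophantine bound is required.

\begin{theorem}[Validity of the amplitude equation]\label{T3}
Assume \eqref{nr}. For each $l$, let $\psi^l$ be a smooth solution on $[0,T]\times\T^3$ of the equation \eqref{amp} of the $l$-th phase, and define $m_l$ by \eqref{m}. Set
\[
W^{(1)}=W_*+\e\sum_l\big(\psi^l,\ c_l^\pm m_l^\pm,\ b_l^\pm m_l^\pm\big)(\e t,\e x',\tau_lt+\xi_l\cdot x',x_3).
\]
There are $\sigma_0,C>0$ and $\eta(\e)\to0$ such that the following holds for small $\e$. Every state with $\sigma:=\|W_0-W^{(1)}(0)\|_{X^s}\le\sigma_0\e$ generates a solution on $[0,T/\e]$, and
\[
\|W-W^{(1)}\|_{X^s}\le C\big(\sigma+\e\,\eta(\e)\big).
\]
States with $\sigma\le C\e^2$ exist. If $d=1$, one can take $\eta(\e)=\e$.
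\end{theorem}

The time $T$ need not be small, and $\gamma=0$ is allowed. The $X^s$ norm controls $u,h,\na'f$ and their first derivatives in $L^\infty$. For example, if $d=1$ and $\sigma\le C\e^2$, then in the original variables
\[
f=\e^2\psi+O(\e^{5/2}),\qquad \na'^2f=\xi\otimes\xi\,\p_\theta^2\psi+O(\e),
\]
uniformly on $[0,T]\times\T^2$.

For the last result let $d=1$, and return to the original variables. A \emph{wave family of accuracy $M$} on $[0,T]$ has the form
\[
f^a=\e^2\mathsf F_\e(t,x',\theta),\qquad (u^a,h^a,p^a)^\pm=(U^\pm,H^\pm,0)+\e\,\mathsf V^\pm_\e\Big(t,x',\theta,\frac{x_3-f^a}\e\Big).
\]
We require that $\mathsf F_\e$ be bounded in $C^\infty$, that $\mathsf V_\e^\pm(t,y,\theta,Y)$ and each of its derivatives be $O(e^{-\kappa|Y|}+\e)$ for some $\kappa>0$, and that every equation in \eqref{mhd}--\eqref{bc} hold up to $O(\e^M)$ in $L^\infty$. The truncated WKB expansions of \cite{PC} provide such families for every $M$.

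\begin{theorem}[Expansions to all orders]\label{T4}
There is $M_0=M_0(s)$ such that, for every wave family $W^a$ of accuracy $M>M_0+1$ and all small $\e$, there is an exact solution on the same time interval which satisfies, after rescaling,
$\|W-W^a\|_{X^s}\le C\e^{M-M_0}$.
\end{theorem}

The proof rests on the key idea of \cite{SWZ1,SWZ2}. The front solves a strictly hyperbolic equation, in which the two Dirichlet--Neumann operators cancel to leading order. Together with the vorticity and the current, it determines the fields without loss of derivatives. We need this scheme on a domain of size $1/\e$ and for a time $1/\e$, which requires three additions.

First, the word-length weight $w$ makes the product estimates and Sobolev embeddings uniform in $\e$. It replaces the auxiliary phase variables in the singular equations of Joly, M\'etivier and Rauch \cite{JMR}. For fixed $\e$ it defines the usual Sobolev spaces, so the local theory of \cite{SWZ1} applies directly. Second, we prove the Dirichlet--Neumann cancellation with a small constant, by a reflection argument. Third, the div-curl system degenerates at low frequencies, and these are controlled by the planar linearized system instead. Passing from approximate to exact solutions by a stability estimate follows the strategy of Gu\`es \cite{Gu}.

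Section 2 contains the function spaces and the cancellation estimate. Section 3 reformulates the problem, and Section 4 treats two linear systems. Theorems \ref{T1} and \ref{T2} are proved in Section 5. Approximate solutions are constructed in Section 6, and Theorems \ref{T3} and \ref{T4} are proved in Section 7.

\section{Weighted spaces and the Dirichlet--Neumann operator}

The definition of $w$ gives, uniformly in $\e$,
\begin{equation}\label{w}
|w(k)-w(k')|\le w(k-k'),\qquad c|k|\le w(k)\le1+2|k|/\e,\qquad \sum_kw(k)^{-d-3}\le C.
\end{equation}
For the last bound, compare with the sum of $(1+|j|_1+|n|_1)^{-d-3}$ over $\Z^{2+d}$. In particular $\|\na a\|_{r-1}\ls\|a\|_r$. For fixed $\e$, the norm of $X^s$ is equivalent to that of $H^{s+3/2}\times H^{s+1}\times H^{s+1}$. We write
\[
s_0=d+3,\qquad \mathsf M=|D'|^{1/2}\w^s,\qquad |g|_\Gamma=\|\langle D'\rangle^{1/2}\w^sg\|_{L^2(\Gamma)}.
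\]

\begin{lemma}\label{prod}
Let $r\ge s$ and $0\le l\le r$.

{\rm(a)} $\sum_k\sup_{x_3}|\hat a(k,x_3)|\ls\|a\|_{s_0}$.

{\rm(b)} The norms $\|\cdot\|_r$ and $\|\cdot\|_{r,1}$ satisfy $\|ab\|\ls\|a\|\|b\|$, and
\[
\|[\w^{r-l}\p_3^l,a]b\|_{L^2}\ls\|a\|_r\|b\|_{r-1}.
\]

{\rm(c)} $|a|_\Gamma\ls\|a\|_{s,1}$, and $\|[\mathsf M,a]\na'b\|_{L^2(\Gamma)}\ls|a|_\Gamma|b|_\Gamma$.

{\rm(d)} If $a(x)=\mathsf a(\e x',\xi_1\cdot x',\dots,\xi_d\cdot x',x_3)$, then $\|a\|_r$ is bounded by a constant times the $H^{r+s_0}$ norm of $\mathsf a$ on $\T^{2+d}\times\{0<|x_3|<1/\e\}$.
\end{lemma}

\begin{proof}
Part (a) follows from the Sobolev inequality in $x_3$, the Cauchy--Schwarz inequality in $k$, and \eqref{w}.

For (b), let $\ell=k-k'$. For integers $m\ge1$, \eqref{w} gives
\[
w(k)^m\ls w(\ell)^m+w(k')^m,\qquad |w(k)^m-w(k')^m|\ls w(\ell)w(k')^{m-1}+w(\ell)^m .
\]
By the Leibniz rule, every term to be estimated is dominated on the Fourier side by a convolution
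\[
|w^{i_1}\p_3^{l_1}\hat a|*|w^{i_2}\p_3^{l_2}\hat b|,\qquad i_1+l_1+i_2+l_2\le r.
\]
In the commutator we also have $i_2+l_2\le r-1$. One factor has order at most $r/2$. Since $r/2+s_0\le r-1$, part (a) bounds this factor in $\ell^1_kL^\infty_{x_3}$, and Young's inequality applies. The product rule then gives the claim for $\|\cdot\|_{r,1}$.

The first bound in (c) is the one-dimensional trace inequality. For the second, put $\mu(k)=|k|^{1/2}w(k)^s$. Using $\big||k|^{1/2}-|k'|^{1/2}\big||k'|\le|\ell||k'|^{1/2}$ and $|k'|\ls w(k')$, we find
\[
|\mu(k)-\mu(k')||k'|\ls w(\ell)^{3/2}\langle k'\rangle^{1/2}w(k')^s+w(k')^{3/2}\langle\ell\rangle^{1/2}w(\ell)^s .
\]
Young's inequality applies again.

For (d), expand $\mathsf a$ in Fourier series, use $w(\e j+\sum n_l\xi_l)\le1+|j|_1+|n|_1$, and apply the triangle and Cauchy--Schwarz inequalities.
\end{proof}

For $g$ of mean zero, let $\cH^\pm g$ be harmonic in $\Omega^\pm$, with $\p_3\cH^\pm g=g$ on $\Gamma$ and $\p_3\cH^\pm g=0$ on the wall. We normalize it so that
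\[
\cH^\pm g|_\Gamma=\mp\nu^{-1}g,\qquad \nu(k)=|k|\tanh(|k|/\e).
\]
Every nonzero frequency has $|k|\ge\e$, so $\nu(k)\approx|k|$. The explicit Fourier formulas for $\cE$ and $\cH$ give
\begin{equation}\label{ext}
\begin{aligned}
&\|\na\cE g\|_r^2\approx\sum w^{2r}(|k|+\e)|\hat g|^2,&&\|\na^2\cE g\|_r^2\approx\sum w^{2r}|k|^3|\hat g|^2,\\
&\|\cE g\|_r^2\ls\|\na\cH g\|_r^2\approx\sum w^{2r}|k|^{-1}|\hat g|^2,&&\|\na^2\cH g\|_r^2\approx\sum w^{2r}|k||\hat g|^2,
\end{aligned}
\end{equation}
where $g$ has mean zero in the second line. From $|\hat a(k,0)|^2\le\e\|\hat a\|^2+2\|\hat a\|\|\p_3\hat a\|$ we also obtain
\begin{equation}\label{tr}
|k|\,|\hat a(k,0)|^2\ls\|\widehat{\na a}(k,\cdot)\|_{L^2}^2 .
\end{equation}

Let $\Q$ be the orthogonal projection onto gradients of periodic $H^1$ functions on the whole slab. Let $\Q^\pm$ be the corresponding projections on $\Omega^\pm$, and put $\PP^\pm=I-\Q^\pm$. They commute with $\w$. If $\na q$ is the projection of $G$, then $\p_3^2q=\dv G-\Delta'q$ in $\Omega^\pm$. Induction on the number of normal derivatives shows that all these projections are bounded for $\|\cdot\|_r$, uniformly in $\e$.

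Associated with $\vp$ we define
\[
J=1+\p_3\vp,\qquad P_1(\vp)a=(\p_3\vp\,a',-\na'\vp\cdot a'),\qquad P=I+P_1(\vp),\qquad \A=J^{-1}PP^T .
\]
In the coordinate $\Phi$, the gradient becomes $\na^\vp=J^{-1}P^T\na$ and the divergence of $a$ becomes $J^{-1}\dv(Pa)$. Also $\A=\det(D\Phi)(D\Phi^TD\Phi)^{-1}$. When $\|\na\vp\|_{s,1}$ is small, $1/J$ is given by a convergent series in the algebras of Lemma \ref{prod}(b).

The next result is the uniform version of the fact, used in \cite{SWZ1,SWZ2}, that the difference of the two Dirichlet--Neumann operators has order zero.

\begin{proposition}\label{DN}
There is $\delta_0>0$ such that, if $\e\le\delta\le\delta_0$, $\|\na\vp\|_{s,1}\le\delta$ and $q^+=q^-$ on $\Gamma$, then
\[
\big\|\mathsf M\big((\A\na q)_3^++(\A\na q)_3^-\big)\big\|_{L^2(\Gamma)}\ls\|\dv(\A\na q)\|_s+\delta\|\na q\|_s .
\]
The divergence is taken separately in $\Omega^+$ and $\Omega^-$.
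\end{proposition}

\begin{proof}
Denote the right-hand side by $K$. Put $Q=\w^sq$ and $E=[\w^s,\A]\na q$. Since $\p_iE=[\w^s,\p_i\A]\na q+[\w^s,\A]\p_i\na q$, Lemma \ref{prod}(b) gives $\|E\|_{H^1}\ls\delta\|\na q\|_s$. Therefore
\[
\|\dv(\A\na Q)\|_{L^2}+\delta\|\na Q\|_{L^2}\ls K .
\]
Moreover $\w^s(\A\na q)_3=(\A\na Q)_3+E_3$. By \eqref{tr}, it suffices to bound the $\dot H^{1/2}$ norm of $(\A\na Q)_3^++(\A\na Q)_3^-$. These traces are understood through Green's formula.

Let $O(x')$ be the orthogonal reflection in the tangent plane of the front. On $\Gamma$, define $\beta(x')$ by
\[
(D\Phi^-)^{-1}O\,\p_3\Phi^+=-e_3+\beta .
\]
Then $\|\beta\|_{C^2}\ls\delta$ by Lemma \ref{prod}(a). Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $(-\frac12,\frac12)$. The map
\[
\mathcal R(x)=(x',-x_3)+x_3\chi(x_3)\beta(x')
\]
is a diffeomorphism of $\Omega^+$ onto $\Omega^-$. On $\Gamma$ it satisfies $D(\Phi^-\circ\mathcal R)=O\,D\Phi^+$. Thus $\Phi^-\circ\mathcal R$ and $\Phi^+$ induce the same metric at points of $\Gamma$. Let $\A^*$ be the matrix of the Laplacian in the coordinate $\Phi^-\circ\mathcal R$. It follows that, in $\Omega^+$,
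\begin{equation}\label{AA}
|\A^*-\A|\ls\delta\min(x_3,1),\qquad|\na\A^*|+|\na\A|\ls\delta .
\end{equation}

The function $Q^*=Q^-\circ\mathcal R$ satisfies $\|\dv(\A^*\na Q^*)\|_{L^2}\ls K$, and $(\A^*\na Q^*)_3=-(\A\na Q)_3^-$ on $\Gamma$. We sum interior elliptic estimates over balls of radius comparable to $\min(x_3,1)$. This gives
\[
\|\min(x_3,1)\na^2Q^*\|_{L^2(x_3<1/(2\e))}\ls\|\na Q\|_{L^2}+K .
\]
By \eqref{AA}, the field $(\A^*-\A)\na Q^*$ has $H^1$ norm $O(K)$ in this region. Its trace on $\Gamma$ vanishes, because its quotient by $x_3$ belongs to $L^2$. Hence $Z=Q^+-Q^*$ satisfies $\|\dv(\A\na Z)\|_{L^2(x_3<1/(2\e))}\ls K$ and
\[
Z=0,\qquad(\A\na Z)_3=(\A\na Q)_3^++(\A\na Q)_3^-\qquad\text{on }\Gamma .
\]

Put $Y=\chi(\e x_3)Z$. Since $\|Z\|_{L^2}\le\e^{-1}\|\na Z\|_{L^2}$ and $\e\le\delta$, we have
\[
\|\dv(\A\na Y)\|_{L^2}+\delta\|\na Y\|_{L^2}\ls K .
\]
Dirichlet regularity gives $Y\in H^2\cap H^1_0$. The boundary is flat, so
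\[
\|\na^2Y\|_{L^2}=\|\Delta Y\|_{L^2}\ls K+\delta\|\na^2Y\|_{L^2}.
\]
For small $\delta_0$ we conclude that $\|\na(\A\na Y)\|_{L^2}\ls K$. Now apply \eqref{tr} to $(\A\na Y)_3$.
\end{proof}

\section{Reformulation of the problem}

In the harmonic coordinate, the constraints and the kinematic condition read
\begin{equation}\label{con}
\begin{gathered}
\dv(Pu)=\dv(Ph)=0\ \text{ in }\Omega^\pm,\\
(Pu)_3^\pm=\p_tf,\quad(Ph)_3^\pm=0\ \text{ on }\Gamma,\qquad(Pu)_3=(Ph)_3=0\ \text{ on the walls}.
\end{gathered}
\end{equation}
They are linear in $(f,Pu,Ph)$. The material derivative and the derivative along $h$ become
\[
\cD=\p_t+u'\cdot\na'+J^{-1}\big((Pu)_3-\p_t\vp\big)\p_3,\qquad \cB=h'\cdot\na'+J^{-1}(Ph)_3\p_3 .
\]
Both are tangent to $\Gamma$ and to the walls. An approximate solution satisfies \eqref{con}, $[p]=0$, and
\begin{equation}\label{eq}
\cD u-\cB h+\na^\vp p=R^u,\qquad\cD h-\cB u=R^h .
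\end{equation}
The first identity below is the front equation of \cite{SWZ1,SWZ2}.

\begin{lemma}\label{ident}
Let $\Box^\pm=\p_t^2+2u_i^\pm\p_i\p_t+(u_i^\pm u_j^\pm-h_i^\pm h_j^\pm)\p_i\p_j$, with summation over $i,j=1,2$. If \eqref{con} and \eqref{eq} hold, then
\begin{align}
&\Box^\pm f=-(\A\na p)_3^\pm+(PR^u)_3^\pm\quad\text{on }\Gamma,\label{front}\\
&\dv(\A\na p)=-J\operatorname{tr}\big((\na^\vp u)^2-(\na^\vp h)^2\big)+\dv(PR^u)\quad\text{in }\Omega^\pm,\label{pois}\\
&\Q^\pm(PR^h)=0.\label{tang}
\end{align}
\end{lemma}

\begin{proof}
On $\Gamma$ we have $u_3=\cD f$ and $h_3=\cB f$. Differentiating along $\cD$ and $\cB$ gives
\[
(\cD u-\cB h)\cdot N=\Box f,\qquad(\cD h-\cB u)\cdot N=0 .
\]
The first relation is \eqref{front}. Taking the divergence of \eqref{eq} in physical coordinates gives \eqref{pois} and $\dv(PR^h)=0$. Since $(PR^h)_3$ vanishes on $\Gamma$ and on the walls, \eqref{tang} follows.
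\end{proof}

Suppose that $\dv v=0$ in $\Omega^\pm$ and $v_3=0$ on the wall. Then
\[
|\hat v_3(k,0)|^2\le2\|\hat v_3\|\|\p_3\hat v_3\|\le2|k|\|\hat v\|^2 .
\]
In particular $v_3|_\Gamma$ has mean zero, and \eqref{ext} yields
\begin{equation}\label{phit}
\|\cE(v_3|_\Gamma)\|_{r,1}\ls\|v\|_{r,1}.
\end{equation}
Applied to $v=Pu-U$, this controls $\p_t\vp$.

\section{Div-curl system and the planar system}

\begin{lemma}\label{dc}
If $\dv a=0$ in $\Omega^\pm$ and $a_3=0$ on the wall, then
\[
\|a\|_{s,1}\ls\|\w^sa\|_{L^2}+\|\curl a\|_s+\|\mathsf Ma_3\|_{L^2(\Gamma)} .
\]
\end{lemma}

\begin{proof}
Write $a=\na\cH(a_3|_\Gamma)+a^0$. The field $a^0$ is divergence free and tangent to the flat boundary, so $\|\w^s\na a^0\|_{L^2}=\|\w^s\curl a\|_{L^2}$. With \eqref{ext}, this bounds $\|\w^s\na a\|_{L^2}$. The components of $\p_3a$ are linear combinations of those of $\curl a$ and $\na'a$. Induction on the number of normal derivatives completes the proof.
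\end{proof}

Put $D_0=\p_t+U^\pm\cdot\na$ and $B_0=H^\pm\cdot\na$. The linearization at the planar sheet is
\begin{equation}\label{lin}
\begin{gathered}
D_0u-B_0h+\na p=G^u,\qquad D_0h-B_0u=G^h,\qquad\dv u=\dv h=0,\\
u_3=D_0f,\quad h_3=B_0f,\quad[p]=0\ \text{ on }\Gamma,\qquad u_3=h_3=0\ \text{ on the walls}.
\end{gathered}
\end{equation}

\begin{lemma}\label{planar}
For a solution of \eqref{lin}, the quantity $\mathcal L=\|\w^s(u,h,\na\cE f)\|_{L^2}$ satisfies
\[
\mathcal L(t)\ls\mathcal L(0)+\int_0^t\|\w^s(G^u,G^h)\|_{L^2}\,dt' .
\]
If $\Q^\pm G^h=0$, then \eqref{lin} has a solution with zero initial data, determined by \eqref{ode1}--\eqref{ode2} below.
\end{lemma}

\begin{proof}
The constraints say that $\Q^\pm u=\na\cH^\pm D_0f$, that $\Q^\pm h=\na\cH^\pm B_0f$, and that $\hat f(0)$ is constant in time. Applying $\PP^\pm$ to the equations gives
\begin{equation}\label{ode1}
(D_0-\iota B_0)\PP^\pm(u+\iota h)=\PP^\pm(G^u+\iota G^h),\qquad\iota=\pm1 .
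\end{equation}
Write $\Q^\pm G^u=\na\pi^\pm$. The gradient part of the first equation is $\cH^\pm(D_0^2-B_0^2)f+p=\pi^\pm$, up to a function of time. Taking the jump across $\Gamma$ gives, for $k\ne0$,
\[
\big((\p_t+i\bar U\cdot k)^2+\q(k)\big)\hat f=-\tfrac12\nu[\hat\pi].
\]
Hence $y_\iota=|k|^{-1/2}(\p_t+i\bar U\cdot k+i\iota\sqrt{\q(k)})\hat f$ solves
\begin{equation}\label{ode2}
\big(\p_t+i\bar U\cdot k-i\iota\sqrt{\q(k)}\big)y_\iota=-\tfrac12|k|^{-1/2}\nu[\hat\pi].
\end{equation}
By \eqref{tr}, the right-hand side is $O(\|\hat G^u(k,\cdot)\|_{L^2})$. By \eqref{syr} and \eqref{ext},
\[
\mathcal L^2\approx\|\w^s\PP^\pm(u,h)\|_{L^2}^2+\sum_{k\neq0}\sum_\iota w^{2s}|y_\iota|^2+\e|\hat f(0)|^2 .
\]
The homogeneous flows of \eqref{ode1}--\eqref{ode2} are unitary, which proves the estimate. The computation can be reversed when $\Q^\pm G^h=0$. The additive constants in $p^\pm$ are then chosen to cancel the mean of $[p]$.
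\end{proof}

\section{Uniform estimates}

We use the local theory of \cite{SWZ1} in the following form. Let $r\ge3$ be an integer. Consider a state in $H^{r+1/2}\times H^r\times H^r$ whose front stays away from the walls, and whose tangential traces satisfy \eqref{syr} uniformly along the front. It generates a unique local solution, bounded in the same spaces. The time of existence depends only on the norm of the datum and on these two margins. We apply this for fixed $\e$, with $r=s+1$.

\begin{proposition}\label{apriori}
There are $\delta_0,C_1>0$ with the following property. Let $W$ be such a solution and $(W^a,p^a)$ an approximate solution on $[0,t_1]$. Suppose that $\e\le\delta\le\delta_0$ and
\[
\|W-W_*\|_{X^s}\le\delta,\qquad\|W^a-W_*\|_{X^{s+1}}+\|\na p^a\|_{s+1}\le\delta .
\]
Then $\cN=\|W-W^a\|_{X^s}$ satisfies, for $0\le t\le t_1$,
\[
\cN(t)\le C_1e^{C_1\delta t}\Big(\cN(0)+\int_0^t\|R\|_{s,1}\,dt'\Big).
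\]
\end{proposition}

\begin{proof}
A dot denotes the exact quantity minus the approximate one. Operators without a superscript $a$ belong to $W$. Put $\varrho=\|R\|_{s,1}$ and $\cG=\delta\cN+\varrho$. Products are estimated by Lemma \ref{prod} throughout.

\smallskip
\emph{Step 1. The difference equations and the pressure.}
Let $\dot v=Pu-P^au^a$. Then $\|\dot v\|_{s,1}\ls\cN$, and \eqref{phit} gives
\[
\|\p_t\dot\vp\|_{s,1}\ls\cN,\qquad\|\p_t\vp\|_{s,1}+\|\p_t\vp^a\|_{s+1,1}\ls\delta .
\]
Thus the coefficients of $\cD-\cD^a$, $\cB-\cB^a$ and $\na^\vp-\na^{\vp^a}$ are $O(\cN)$ in $\|\cdot\|_{s,1}$. These operators contain no time derivative. The gradients of $u^a,h^a,p^a$ are $O(\delta)$ in the same norm. Subtracting the two copies of \eqref{eq}, we get
\begin{equation}\label{diff}
\cD\dot u-\cB\dot h+\na^\vp\dot p=F^u,\qquad\cD\dot h-\cB\dot u=F^h,\qquad\|(F^u,F^h)\|_{s,1}\ls\cG .
\end{equation}

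We have $\dot v=P\dot u+P_1(\dot\vp)u^a$, and \eqref{eq} gives $\|\p_tu^a\|_s\ls\delta+\varrho$. Hence \eqref{diff} implies
\[
\|\p_t\dot v+\A\na\dot p\|_s\ls\cN+\varrho .
\]
By \eqref{con}, $\Q\,\p_t\dot v=0$. Since $[\dot p]=0$, we also have $\Q\na\dot p=\na\dot p$. Apply $\Q$ and absorb the term containing $\A-I$. Returning to \eqref{diff}, we obtain
\begin{equation}\label{pres}
\|\na\dot p\|_s+\|\p_t(\dot u,\dot h)\|_s\ls\cN+\varrho .
\end{equation}
The special case $W^a=W_*$ gives $\|\p_t(u,h)\|_s\ls\delta$.

\smallskip
\emph{Step 2. The estimate without the last derivative.}
Set
\[
\tilde u=\dot v-P_1(\dot\vp)U,\qquad\tilde h=Ph-P^ah^a-P_1(\dot\vp)H .
\]
The fields $P_1(\dot\vp)U$ and $P_1(\dot\vp)H$ are divergence free. Therefore $(\dot f,\tilde u,\tilde h)$ satisfies exactly the constraints in \eqref{lin}. Moreover,
\begin{equation}\label{tilde}
\tilde u-\dot u=P_1(\dot\vp)(u-U)+P_1(\vp^a)\dot u,
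\end{equation}
and likewise for $\tilde h-\dot h$. These differences are $O(\delta\cN)$ in $\|\cdot\|_{s,1}$. By Step 1, their time derivatives are $O(\cG)$ in $\|\cdot\|_s$.

It follows from \eqref{diff} and \eqref{pres} that $(\dot f,\tilde u,\tilde h,\dot p)$ solves \eqref{lin} with $\|(G^u,G^h)\|_s\ls\cG$. By Lemma \ref{planar},
\begin{equation}\label{E1}
\mathcal L(t):=\|\w^s(\tilde u,\tilde h,\na\dot\vp)\|_{L^2}\ls\cN(0)+\int_0^t\cG .
\end{equation}

\smallskip
\emph{Step 3. The vorticity and the current.}
Put $z_\iota=\na^\vp\times(\dot u+\iota\dot h)$ for $\iota=\pm1$. Taking the physical curl of \eqref{diff} removes the pressure. The commutators are bilinear in $\na^\vp(u,h)$ and $\na^\vp(\dot u,\dot h)$. Hence
\[
\|(\cD-\iota\cB)z_\iota\|_s\ls\cG .
\]
The vector field $\cD-\iota\cB$ is tangent to the boundary, and it differs from a constant field by $O(\delta)$ in $\|\cdot\|_s$. Commute it with $\w^{s-l}\p_3^l$ by Lemma \ref{prod}(b). The $L^2$ estimate for transport equations then gives
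\begin{equation}\label{E2}
\mathcal V(t):=\|z_1\|_s+\|z_{-1}\|_s\ls\cN(0)+\int_0^t\cG .
\end{equation}

\smallskip
\emph{Step 4. The front.}
Subtracting the two copies of \eqref{front} and of \eqref{pois}, we find
\[
\big|\Box^\pm\dot f+(\A\na\dot p)_3^\pm\big|_\Gamma\ls\cG,\qquad\|\dv(\A\na\dot p)\|_s\ls\cG .
\]
Here we used that $\na\p_t\vp^a$, $\na^2\vp^a$ and $\na p^a$ are $O(\delta)$ in $\|\cdot\|_{s,1}$. Add the equations from the two sides. Proposition \ref{DN} and \eqref{pres} show that
\[
\|\mathsf M(\Box^++\Box^-)\dot f\|_{L^2(\Gamma)}\ls\cG .
\]
Let $F=\mathsf M\dot f$. Since $|\p_t\dot f|_\Gamma+|\na'\dot f|_\Gamma\ls\cN$, Lemma \ref{prod}(c) gives $\|(\Box^++\Box^-)F\|_{L^2(\Gamma)}\ls\cG$.

Now put $\bar u=\frac12(u'^++u'^-)$ and $\mathsf D=\p_t+\bar u\cdot\na'$. Then
\[
\tfrac12(\Box^++\Box^-)=\mathsf D^2-q_{ij}\p_i\p_j-(\mathsf D\bar u)\cdot\na',\qquad q_{ij}=\tfrac12\sum_\pm h_i^\pm h_j^\pm-\tfrac14[u_i][u_j].
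\]
For small $\delta_0$, the matrix $(q_{ij})$ is uniformly positive by \eqref{syr}. By Step 1, the first derivatives of $\bar u$ and $q_{ij}$ in space and time are $O(\delta)$ in $L^\infty$. Differentiating $\int_\Gamma(\mathsf DF)^2+q_{ij}\p_iF\p_jF$ in time therefore yields
\begin{equation}\label{E3}
\mathcal F(t):=\|(\p_tF,\na'F)\|_{L^2(\Gamma)}\ls\cN(0)+\int_0^t\cG .
\end{equation}

Steps 3 and 4 concern linear transport and wave equations with Lipschitz coefficients and $L^2$ sources, after commutation. Their energy inequalities hold at the present regularity by the usual mollification argument. The same argument gives continuity in time in the energy norms.

\smallskip
\emph{Step 5. Conclusion.}
By \eqref{ext}, $\|\na\dot\vp\|_{s,1}\ls\mathcal L+\mathcal F$. By \eqref{tilde},
\[
\|(\curl\tilde u,\curl\tilde h)\|_s\ls\mathcal V+\delta\cN .
\]
The normal traces of $\tilde u$ and $\tilde h$ are $D_0\dot f$ and $B_0\dot f$. Lemma \ref{dc} now gives
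\[
\cN\ls\mathcal L+\mathcal V+\mathcal F+\delta\cN .
\]
Absorb the last term and use \eqref{E1}--\eqref{E3}. We obtain $\cN(t)\ls\cN(0)+\int_0^t(\delta\cN+\varrho)$, and Gronwall's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
The solution is continuous in $X^s$, by the continuity just noted and the div-curl estimate. As long as $\|W-W_*\|_{X^s}\le\delta_0$, its Sobolev norms are bounded for fixed $\e$, and the stability condition holds uniformly. The front also stays away from the walls, because $|f|\le\e^{-1}\|\p_3\vp\|_{L^\infty}$. Thus the solution can be continued. We may assume $C_1\ge1$.

For Theorem \ref{T1}, take $W^a=W_*$ and $\delta=3C_1A\e$. If $c$ is small, Proposition \ref{apriori} improves the bound $\cN\le\delta$ to $\cN\le2C_1A\e$ on $[0,c/(A\e)]$.

For Theorem \ref{T2}, take $\delta=(A+1)\e$. As long as $\cN\le\e$, the proposition gives
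\[
\cN\le C_1e^{C_1(A+1)T}\sigma .
\]
This is at most $\e/2$ if $\sigma_0$ is small. In both cases a continuity argument completes the proof.
\end{proof}

\section{Construction of the approximate solution}

In this section and the next, $a=O(\e^m)$ means that $a$ and its time derivatives are bounded by $C\e^m$ in $\|\cdot\|_r$, uniformly on $[0,T/\e]$, for each fixed $r$ and small $\e$. On $\Gamma$ we use the norm $\|\w^r\cdot\|_{L^2}$.

A \emph{cross series} is a sum
\[
\sum_\alpha\mathsf s_\alpha(\e t,x_3)\,e^{i\tau_\alpha t+i(\xi_\alpha+\e j)\cdot x'},\qquad(\tau_\alpha,\xi_\alpha)=n(\tau_l,\xi_l)+n'(\tau_{l'},\xi_{l'}),
\]
over $\alpha=(l,l',n,n',j)$ with $l\ne l'$ and $nn'\ne0$. The coefficients may depend on $\e$. We require the $L^2(dx_3)$ norms of $\mathsf s_\alpha$ and of its derivatives to decrease rapidly in $(n,n',j)$, uniformly in $\e$ and $t$. Cross series on $\Gamma$ are defined in the same way. When $d=1$, every cross series is zero.

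\begin{proposition}\label{approx}
For profiles as in Theorem \ref{T3}, there is an approximate solution with
\[
\|W^a-W^{(1)}\|_{X^r}\le C_r\e^2,\qquad\na p^a=O(\e),\qquad R=\e^2\Sigma+O(\e^3),
\]
for every fixed $r$, where $\Sigma$ is a cross series.
\end{proposition}

\begin{proof}
We omit the superscript $a$. Let $f$ be the front of $W^{(1)}$ minus its spatial mean. This mean is $O(\e^\infty)$, because the profiles have zero mean in $\theta$.

We will repeatedly use the following observation. The mode $(n,j)$ of a smooth profile with phase $(\tau,\xi)$ has frequency $k=n\xi+\e j$. The modes with $\e|j|>|\xi|/2$ contribute $O(\e^\infty)$, since our multipliers grow at most polynomially in $k$ and $1/\e$. For the other modes with $n\ne0$,
\[
|k|\ge|n||\xi|/2,\qquad\nu(k)=|n||\xi|+O(\e\langle j\rangle).
\]
On these modes we may therefore make the replacements
\begin{equation}\label{freeze}
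D_0\to c^\pm\p_\theta,\qquad B_0\to b^\pm\p_\theta,\qquad\na'\to\xi\p_\theta,\qquad\nu\to|\xi||D_\theta|,
\end{equation}
with an error that is smaller by a factor $\e$. Likewise, the vertical profiles of $\cE$ and $\cH$ may be replaced by multiples of $e^{-|n||\xi||x_3|}$. In particular $\vp=O(\e)$.

\smallskip
\emph{Step 1. Potential fields.}
On each side, and for $L\in\{D_0,B_0\}$, solve
\[
\Q^\pm(\A\na\phi_L)=\na\cH^\pm Lf .
\]
This says that $\phi_L$ is harmonic in the physical domain, that $N\cdot\na^\vp\phi_L=Lf$ on the front, and that its normal derivative vanishes on the wall. Since $\A-I=O(\e)$, a Neumann series gives the solution. The fields
\[
u=U+\na^\vp\phi_{D_0},\qquad h=H+\na^\vp\phi_{B_0}
\]
satisfy \eqref{con} exactly. By \eqref{freeze},
\begin{equation}\label{lead}
u-U=\e\sum_lc_lm_l+O(\e^2),\qquad h-H=\e\sum_lb_lm_l+O(\e^2).
\end{equation}
This proves the first assertion.

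We also need the second-order term of $\phi_L$, which has the form familiar from water waves \cite{CS}. Put
\[
\phi_1=\cH Lf,\qquad\phi_2=\cH\dv'(f\na'\phi_1|_\Gamma).
\]
Let $\A_1$ be the part of $\A$ that is linear in $\na\vp$. Since $\phi_1$ is harmonic, a direct computation gives
\[
\A_1\na\phi_1+\na(\vp\,\p_3\phi_1)=\big(\p_3(\vp\na'\phi_1),\,-\dv'(\vp\na'\phi_1)\big).
\]
Adding $\na\phi_2$ to this field makes it divergence free and tangent to the boundary, so that $\Q^\pm$ annihilates the sum. The remaining terms are cubic. Hence
\[
\na(\phi_L-\phi_1-\vp\,\p_3\phi_1-\phi_2)=O(\e^3).
\]
By \eqref{tr},
\begin{equation}\label{phitr}
\phi_L^\pm|_\Gamma=\mp\nu^{-1}Lf+fLf+\nu^{-1}\dv'(f\na'\nu^{-1}Lf)+e_L^\pm,\qquad|D'|^{1/2}e_L^\pm=O(\e^3).
\end{equation}

\smallskip
\emph{Step 2. The induction equation.}
Since both fields are potential flows, $R^h=\na^\vp\zeta+\Xi$ for a periodic function $\zeta$, where
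\[
\Xi=(u-U)\cdot\na^\vp h-(h-H)\cdot\na^\vp u .
\]
Insert \eqref{lead}. The terms that involve a single phase cancel, because $c_lm_l$ and $b_lm_l$ are proportional. Thus $\Xi$ is $\e^2$ times a cross series, up to $O(\e^3)$.

By \eqref{tang}, $\Q^\pm(\A\na\zeta)=-\Q^\pm(P\Xi)$. Therefore $R^h=\PP^\pm\Xi+O(\e^3)$. The projection acts mode by mode and preserves cross series, so $R^h$ has the required form.

\smallskip
\emph{Step 3. The pressure.}
The momentum equation holds exactly with the Bernoulli pressure. In physical coordinates it is
\[
p_B=-D_0\phi_{D_0}+B_0\phi_{B_0}-\tfrac12|\na\phi_{D_0}|^2+\tfrac12|\na\phi_{B_0}|^2 .
\]
Its gradient is $O(\e)$. On the front, the chain rule gives
\[
(L\phi_L)|_{x_3=f}=L(\phi_L|_{x_3=f})-(\p_3\phi_L)|_{x_3=f}\,Lf .
\]
There, up to $O(\e^2)$, we have $\p_3\phi_L=Lf$ and $\na'\phi_L=\mp\na'\nu^{-1}Lf$. With \eqref{phitr}, we obtain
\[
p_B^\pm|_\Gamma=\pm\nu^{-1}(D_0^2-B_0^2)f+\mathcal C_{D_0}-\mathcal C_{B_0}+e^\pm,\qquad|D'|^{1/2}e^\pm=O(\e^3),
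\]
where
\[
\mathcal C_L=-L\big(fLf+\nu^{-1}\dv'(f\na'\nu^{-1}Lf)\big)+\tfrac12(Lf)^2-\tfrac12|\na'\nu^{-1}Lf|^2 .
\]

The multiplier $\nu^{-1}\dv'$ is uniformly bounded. Hence the terms of $\mathcal C_L$ that involve two different phases form $\e^2$ times a cross series.

For the terms with a single phase we use \eqref{freeze}. Products may have a mode $n=0$. On that mode $\nu^{-1}\dv'$ is still bounded, and the outer operator $L$ gains a factor $\e$, in agreement with \eqref{freeze}. The contribution of one phase to $\mathcal C_{D_0}-\mathcal C_{B_0}$ is therefore $\pm\gamma\e^2\mathcal C[\psi]+O(\e^3)$, with
\[
\mathcal C[\psi]=-\p_\theta(\psi\,\p_\theta\psi)-|D_\theta|\big(\psi|D_\theta|\psi\big)+\tfrac12(\p_\theta\psi)^2-\tfrac12(|D_\theta|\psi)^2 .
\]
For $n=n_1+n_2$, the symmetrized symbol of $\mathcal C$ is
\[
\tfrac12\big(n^2-|n|(|n_1|+|n_2|)-n_1n_2-|n_1n_2|\big)=-\frac{2|nn_1n_2|}{|n|+|n_1|+|n_2|}.
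\]
Indeed, both sides equal $-|n_1n_2|$ if $n_1n_2>0$, and $-|n|\min(|n_1|,|n_2|)$ if $n_1n_2<0$.

The dispersion relation gives $\sum_\pm(D_0^2-B_0^2)(\e\psi)=2\e^2\p_\theta\mathcal T\psi+O(\e^3)$. The total contribution of one phase to $[p_B]$ is thus
\[
2\e^2\Big(|\xi|^{-1}|D_\theta|^{-1}\p_\theta\mathcal T\psi+\gamma\,\mathcal C[\psi]\Big)+O(\e^3).
\]
The bracket vanishes by \eqref{amp}.

Finally, add a function of time to $p_B^+$ so that $[p_B]$ has mean zero. Define
\[
p^+=p_B^+-\cE[p_B],\qquad p^-=p_B^- .
\]
Then $[p]=0$. The residual $R^u$ equals $-\na^\vp\cE[p_B]$ in $\Omega^+$ and vanishes in $\Omega^-$. By \eqref{ext}, it has the required form.
\end{proof}

\section{From approximate solutions to exact solutions}

\begin{proof}[Proof of Theorem \ref{T3}]
The state $W^a(0)$ of Proposition \ref{approx} has $\sigma\le C\e^2$. If $d=1$, then $R=O(\e^3)$, so $\int_0^{T/\e}\|R\|_{s,1}\ls\e^2$. The result follows from Theorem \ref{T2}.

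Let $d\ge2$. By \eqref{tang} and Lemma \ref{planar}, the system \eqref{lin} with
\[
(G^u,G^h)=-(R^u,P^aR^h)=-\e^2\Sigma+O(\e^3)
\]
has a solution $(\check W,\check p)$ with zero initial data. We claim that $\|\check W\|_{X^r}=o(\e)$ on $[0,T/\e]$, for every fixed $r$.

Normal derivatives commute with \eqref{ode1}, so it suffices to estimate the solutions of \eqref{ode1}--\eqref{ode2} in the weighted norms. The $O(\e^3)$ part of the source contributes $O(\e^2)$.

Consider one term of the cross series. In Duhamel's formula for \eqref{ode1}, its frequency mismatch tends, as $\e\to0$, to one of the numbers in \eqref{nr}. In \eqref{ode2}, it tends to
\[
\tau_\alpha+\bar U\cdot\xi_\alpha-\iota\sqrt{\q(\xi_\alpha)} .
\]
This limit is also nonzero. Indeed, the quadratic form $(\tau+\bar U\cdot\xi)^2-\q(\xi)$ is Lorentzian, and two non-proportional null vectors of such a form are never orthogonal. Hence $(\tau_\alpha,\xi_\alpha)$ is not null.

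An integration by parts in time now shows that each fixed term contributes $O(\e^2)$. Direct integration bounds the same contribution by $C_\alpha\e$, with $\sum_\alpha C_\alpha<\infty$. Dominated convergence proves the claim. By the equations, the first time derivatives of $\check W$ and $\na\check p$ are also $o(\e)$.

Define $(W^b,p^b)$ by $f^b=f^a+\check f$, $p^b=p^a+\check p$, and
\[
P^bu^b=P^au^a+\check u+P_1(\cE\check f)U,\qquad P^bh^b=P^ah^a+\check h+P_1(\cE\check f)H .
\]
The conditions \eqref{con} and $[p^b]=0$ hold exactly. By \eqref{tilde}, the fields $u^b-u^a-\check u$ and $h^b-h^a-\check h$ are $o(\e^2)$, together with their first derivatives.

In \eqref{eq}, the part that is linear in the corrector cancels $R$ up to $O(\e^3)$. Every other new term is a product of a factor $O(\e)$ and a factor $o(\e)$. The residual of $W^b$ is therefore $o(\e^2)$ in $\|\cdot\|_{s,1}$, and its integral over $[0,T/\e]$ is $o(\e)$. Theorem \ref{T2}, applied to $W^b$, completes the proof.
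\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We rescale the family and pull it back by its harmonic coordinate. Expanding $\mathsf F_\e$ in Fourier series shows that
\[
\vp^a=\e\,\mathsf G_\e(\e t,\e x',\theta,x_3),
\]
with $\mathsf G_\e$ bounded in $C^\infty$ on each side. The last argument of $\mathsf V_\e$ becomes $x_3+\e(\mathsf G_\e-\mathsf F_\e)$. The pulled-back perturbations are thus profiles whose derivatives are $O(\e e^{-\kappa|x_3|}+\e^2)$. By Lemma \ref{prod}(d) and \eqref{ext},
\[
\|W^a-W_*\|_{X^{s+1}}+\|\na p^a\|_{s+1}\ls\e .
\]

The defect in each equation or boundary condition is $O(\e^M)$ in $L^\infty$, and all its derivatives in the rescaled variables are bounded. By interpolation, its derivatives of any fixed order are $O(\e^{M-1})$ in $L^\infty$. By \eqref{w}, the defects and their first two time derivatives are then bounded by $C\e^{M-C_0}$ in the weighted norms of order $s+4$. Here $C_0$ denotes exponents that depend only on $s$.

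It remains to make the constraints exact. By the divergence theorem, the mean of $\p_tf^a$ is of size $\e^{M-C_0}$. We subtract from $f^a$ the change of its mean since $t=0$. Next we replace
\[
P^au^a\ \text{ by }\ \PP^\pm(P^au^a)+\na\cH^\pm\p_tf^a,\qquad P^ah^a\ \text{ by }\ \PP^\pm(P^ah^a),
\]
and we subtract $\cE[p^a]$ from $p^{a,+}$.

The changes in $P^au^a$ and $P^ah^a$ are gradients of solutions of Neumann problems whose data are the defects. Elliptic estimates on the original fixed slab bound these changes, and their time derivatives, by $C\e^{M-C_0}$. The change in the pressure obeys the same bound by \eqref{ext}.

We obtain an approximate solution at distance $C\e^{M-C_0}$ from $W^a$ in $X^{s+1}$, with $\|R\|_{s,1}\ls\e^{M-C_0}$. Apply Theorem \ref{T2} to it, using its own initial value as the datum, and take $M_0=C_0+1$.
\end{proof}

\begin{thebibliography}{SWZ2}

\bibitem[AH]{AH} G. Al\`\i{} and J. K. Hunter, Nonlinear surface waves on a tangential discontinuity in magnetohydrodynamics, Quart. Appl. Math. 61 (2003).

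\bibitem[CL]{CL} Y. Cai and Z. Lei, Global current-vortex sheets in the two-dimensional ideal incompressible MHD, arXiv:2410.20782.

\bibitem[CMST]{CMST} J.-F. Coulombel, A. Morando, P. Secchi and P. Trebeschi, A priori estimates for 3D incompressible current-vortex sheets, Comm. Math. Phys. 311 (2012).

\bibitem[CW]{CW} J.-F. Coulombel and M. Williams, Geometric optics for surface waves in nonlinear elasticity, Mem. Amer. Math. Soc. 263 (2020).

\bibitem[CS]{CS} W. Craig and C. Sulem, Numerical simulation of gravity waves, J. Comput. Phys. 108 (1993).

\bibitem[Gu]{Gu} O. Gu\`es, D\'eveloppement asymptotique de solutions exactes de syst\`emes hyperboliques quasilin\'eaires, Asymptotic Anal. 6 (1993).

\bibitem[HIZ]{HIZ} M. F. Hamilton, Yu. A. Il'insky and E. A. Zabolotskaya, Evolution equations for nonlinear Rayleigh waves, J. Acoust. Soc. Amer. 97 (1995).

\bibitem[Hu]{Hu} J. K. Hunter, Short-time existence for scale-invariant Hamiltonian waves, J. Hyperbolic Differ. Equ. 3 (2006).

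\bibitem[JMR]{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Coherent and focusing multidimensional nonlinear geometric optics, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

\bibitem[LX]{LX} S. Liu and Z. Xin, Local well-posedness of the incompressible current-vortex sheet problems, arXiv preprint (2023).

\bibitem[Ma]{Ma} A. Marcou, Rigorous weakly nonlinear geometric optics for surface waves, Asymptot. Anal. 69 (2010).

\bibitem[Pi]{Pi} O. Pierre, Analytic current-vortex sheets in incompressible magnetohydrodynamics, arXiv:1603.05114.

\bibitem[PC]{PC} O. Pierre and J.-F. Coulombel, Weakly nonlinear surface waves in magnetohydrodynamics, arXiv:1807.00536.

\bibitem[SWZ1]{SWZ1} Y. Sun, W. Wang and Z. Zhang, Nonlinear stability of the current-vortex sheet to the incompressible MHD equations, Comm. Pure Appl. Math. 71 (2018); arXiv:1510.02228.

\bibitem[SWZ2]{SWZ2} Y. Sun, W. Wang and Z. Zhang, Well-posedness of the plasma-vacuum interface problem for ideal incompressible MHD, Arch. Ration. Mech. Anal. 234 (2019); arXiv:1705.00418.

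\end{thebibliography}

\end{document}
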